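\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\rad}{\mathfrak{r}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Corners for the Muskat problem with viscosity jump]{Desingularization of corners of any angle for the Muskat problem with viscosity jump}
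\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Muskat problem for two fluids of different viscosities, starting from a periodic interface with finitely many corners. Neither the angles nor the viscosity contrast are assumed small. Under the Rayleigh--Taylor condition, with a symmetry assumption at convex corners of the more viscous fluid, we construct a solution which is smooth for positive times. Each corner is rounded at an anomalous scale $t^{1/(2-\lambda)}$, where $\lambda\in(1/2,3/2)$ is determined by the angle and the viscosity ratio. In particular, acute corners do not wait, in contrast with the one-phase problem.

The rounded corner is described by an exact self-similar solution, which we construct for every angle and every viscosity ratio by global continuation. The main step is an index computation for the velocity gradient, which prevents the profile from developing a cusp.
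\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The interface between two immiscible fluids in a porous medium evolves according to the Muskat problem. A corner lies exactly at the scaling threshold of this problem, and two opposite behaviors are known. When the viscosities are equal, small corners disappear at once, while drifting by a distance of order $t\log(1/t)$ \cite{GGHP}. When one viscosity is zero, acute corners survive for a positive time \cite{APW}.

In this paper we consider all the viscosity ratios in between, and corners of any size. Here the initial velocity behaves like a power of the distance to the corner. The corner is therefore not rounded at the scale $t$ suggested by the linear equation, and the free evolution is not a valid first approximation, even for a small angle. We replace it by a nonlinear self-similar solution of the second kind.

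\subsection{Presentation of the problem}
Each fluid is incompressible and obeys Darcy's law $\mu u=-\nabla p-\rho\mathbf k$, where $\mathbf k$ points upward. The pressure and the normal velocity are continuous across the interface, which moves with the fluids. The heavier fluid lies below, both are at rest at infinity, and their viscosities differ. There is then exactly one speed $V_*$ for which $\mu V_*+\rho$ has the same value in both fluids. In the frame moving with velocity $V_*\mathbf k$, gravity can be absorbed into the pressure \cite{ST}, and the flow at infinity is uniform and directed from the more viscous fluid to the less viscous one. We work in this frame, take that direction as the $x$ axis, and normalize the speed to one.

Let $\Omega_1,\Omega_2$ be the two phases, with viscosities $\mu_1>\mu_2>0$, and put
\[
[\mu]=\mu_1-\mu_2,\qquad A=\frac{\mu_1-\mu_2}{\mu_1+\mu_2}.
\]
We write points as $z=x+iy=re^{i\theta}$. The interface $\Gamma$ has arclength $s$ and unit tangent $\tau$, with $\Omega_1$ on its left, so that $n=-i\tau$ points into $\Omega_2$. With $\nabla^\perp=(\partial_y,-\partial_x)$ and $u=\nabla^\perp\psi$, Darcy's law reads $\mu\nabla\psi=\nabla^\perp p$. The problem becomes
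\begin{equation}\label{M}
\nabla\cdot(\mu\nabla\psi)=0,\qquad \Gamma(t)\text{ moves with normal velocity }V=u\cdot n=\partial_s\psi .
\end{equation}
The Rayleigh--Taylor condition is $V>0$. For periodic interfaces we work on $\R\times(\R/\Z)$, and $\psi-y$ is required to be periodic and bounded.

Consider first the wedge $\Omega_2=\{|\theta|<\omega\}$, where $0<\omega<\pi$. Let $\lambda=\lambda(\omega)$ be the unique root of
\begin{equation}\label{lambda}
\mu_2\cot(\lambda\omega)+\mu_1\cot(\lambda(\pi-\omega))=0,\qquad 0<\lambda<\min\Big\{\frac\pi\omega,\frac{\pi}{\pi-\omega}\Big\}.
\end{equation}
The first homogeneous solution of the elliptic equation which is odd in $y$ is
\begin{equation}\label{wedge}
\psi_\omega=r^\lambda\frac{\sin\lambda\theta}{\sin\lambda\omega}\quad(0\le\theta\le\omega),\qquad
\psi_\omega=r^\lambda\frac{\sin\lambda(\pi-\theta)}{\sin\lambda(\pi-\omega)}\quad(\omega\le\theta\le\pi).
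\end{equation}
The left side of \eqref{lambda} decreases in $\lambda$. Evaluating it at $1/2$ and at $1$ shows that $\lambda>1/2$, and that $\lambda-1$ has the sign of $\omega-\pi/2$. For $\omega>\pi/2$ the first cotangent is negative, so $\lambda<\min\{\pi/\omega,\pi/(2\pi-2\omega)\}\le 3/2$. Exchanging $\psi$ and $p$ shows that the first nonconstant even solution has exponent $\lambda(\pi-\omega)$.

Our initial interface $\Gamma_0$ is a simple closed curve winding once around the cylinder. It consists of finitely many arcs, smooth up to their endpoints, which meet at corners $P_i$. The angle of $\Omega_2$ at $P_i$ is $2\omega_i\in(0,2\pi)\setminus\{\pi\}$, and $\lambda_i=\lambda(\omega_i)$. Near $P_i$ we always use Cartesian coordinates centered at $P_i$ whose positive $x$ axis bisects $\Omega_2$. We assume:
\begin{itemize}
\item[(S)] Either $\omega_i<\pi/2$ for all $i$, or $\Gamma_0$ is invariant under $y\mapsto-y$ and each corner with $\omega_i>\pi/2$ lies on one of the two lines of symmetry.
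\end{itemize}
Then $\lambda_i$ is the first exponent that can occur at $P_i$. By the theory of transmission problems at corners \cite{Kon,Nic}, the initial stream function satisfies
\begin{equation}\label{expansion}
\psi_0=\psi_0(P_i)+b_i\psi_{\omega_i}+O(r^{\lambda_i+\ep})
\end{equation}
for some $b_i\in\R$ and $\ep>0$. Expansions of this kind are understood after straightening the two arcs, and they can be differentiated in each phase. For such data the Rayleigh--Taylor condition takes the form
\begin{itemize}
\item[(RT)] $\partial_s\psi_0>0$ on $\Gamma_0$ away from the corners, and $b_i>0$ for all $i$.
\end{itemize}

\subsection{Statement of the main results}
We begin with an exact wedge.

\begin{theorem}\label{thm:profile}
Let $\mu_1>\mu_2>0$, $\omega\in(0,\pi)$ and $\lambda=\lambda(\omega)$. There are an even real-analytic function $g_\omega$, and an odd solution $\Psi_\omega$ of $\nabla\cdot(\mu\nabla\Psi_\omega)=0$ for the interface $\Gamma_\omega=\{x=g_\omega(y)\}$, such that
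\begin{equation}\label{profile}
\partial_s\Psi_\omega=z\cdot n>0\quad\text{on }\Gamma_\omega .
\end{equation}
At infinity, with corresponding bounds for all derivatives,
\begin{equation}\label{asymp}
g_\omega(y)=|y|\cot\omega+\frac{\lambda\,|y|^{\lambda-1}}{(2-\lambda)\sin^\lambda\omega}+O(|y|^{\lambda-5/4}),\qquad \Psi_\omega=\psi_\omega+O(r^{\lambda-1/4}).
\end{equation}
Consequently, for each $b>0$,
\begin{equation}\label{ss}
\Gamma(t)=L(t)\Gamma_\omega,\qquad \psi(t,z)=bL(t)^\lambda\Psi_\omega\Big(\frac z{L(t)}\Big),\qquad L(t)=\big((2-\lambda)bt\big)^{\frac1{2-\lambda}},
\end{equation}
is a Rayleigh--Taylor stable solution of \eqref{M} issuing from the wedge, with initial stream function $b\psi_\omega$.
\end{theorem}

Our main result states that these solutions describe the evolution of general corners.

\begin{theorem}\label{thm:main}
Let $\mu_1>\mu_2>0$, and let $\Gamma_0$ satisfy \emph{(S)} and \emph{(RT)}. There are $t_*,\gamma>0$ and a solution $\Gamma(t)$, $0<t\le t_*$, of \eqref{M} with the following properties. Each $\Gamma(t)$ is a smooth embedded curve on which $V>0$. As $t\to0$, $\Gamma(t)\to\Gamma_0$ uniformly, and in $C^2$ away from the corners. In a fixed neighborhood of $P_i$ the interface is a graph $x=g_i(t,y)$, and
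\begin{equation}\label{mainest}
\Big|\partial_y^k\Big(g_i(t,y)-L_i\,g_{\omega_i}\Big(\frac y{L_i}\Big)\Big)\Big|\le C\,(t^\gamma+|y|)\,(L_i+|y|)^{1-k},\qquad k=0,1,2,
\end{equation}
where $L_i=L_i(t)=((2-\lambda_i)b_it)^{1/(2-\lambda_i)}$.
\end{theorem}

The hypotheses can be met with corners of every angle.

\begin{corollary}\label{cor}
For every $\mu_1>\mu_2>0$ and every slope $m>0$, the triangular wave $x=m\operatorname{dist}(y,\Z)$ satisfies \emph{(S)} and \emph{(RT)}. Hence it is the initial value of a solution which is smooth for $t>0$.
\end{corollary}

\begin{remark}
At time $t$ the corner has moved by a distance comparable to $L_i(t)$ in our frame, and the largest curvature near it is comparable to $1/L_i(t)$. The exponent $1/(2-\lambda_i)$ lies in $(2/3,1)$ at a convex corner of the less viscous fluid, and in $(1,2)$ at a convex corner of the more viscous one. Thus the crests and the troughs of a triangular wave are rounded at different powers of $t$. Formally, expanding $t^{1/(2-\lambda)}$ at $\lambda=1$ gives back the logarithmic drift of \cite{GGHP}.
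\end{remark}

\begin{remark}
In the one-phase problem the corresponding exponent exceeds $2$ at an acute corner, and this produces a waiting time. Here $\lambda<3/2$, however small $\mu_2>0$ may be.
\end{remark}

\begin{remark}
Some restriction like (S) is needed. If $\omega_i>\pi/2$, the even mode has exponent $\lambda(\pi-\omega_i)<1$. Unless its coefficient vanishes, the initial normal velocity tends to $+\infty$ on one side of the corner and to $-\infty$ on the other. The Rayleigh--Taylor condition then fails, even for a very small corner. Symmetry removes this mode.
\end{remark}

\begin{remark}
Both theorems are existence statements. We do not prove that the profile, or the solution issuing from $\Gamma_0$, is unique.
\end{remark}

\subsection{Historical considerations}
For smooth interfaces with a viscosity jump, local well-posedness under the Rayleigh--Taylor condition was proved by Ambrose \cite{Amb} and by C\'ordoba, C\'ordoba and Gancedo \cite{CCG}. Matioc \cite{Mat} and H.~Q.~Nguyen and Pausader \cite{NP} lowered the regularity, the latter to all subcritical Sobolev spaces. Global solutions with small data were obtained by Siegel, Caflisch and Howison \cite{SCH}, and in critical spaces by Gancedo, Garc\'ia-Ju\'arez, Patel and Strain \cite{GGPS} and by H.~Q.~Nguyen \cite{Ng}. Very recently Abels, Matioc and Walker \cite{AMW} reached large data in the critical spaces $B^{1+1/p}_{p,1}$. In all these results the slope is continuous.

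More is known about corners when the viscosities are equal. Discontinuous slopes are allowed, under size restrictions, by Cameron \cite{Cam}, by Chen, Q.-H.~Nguyen and Xu \cite{CNX}, and in \cite{XCCHN}. Garc\'ia-Ju\'arez, G\'omez-Serrano, H.~Q.~Nguyen and Pausader \cite{GGNP} constructed self-similar solutions from small corners and computed large ones numerically. Our starting point is the work of Garc\'ia-Ju\'arez, G\'omez-Serrano, Haziot and Pausader \cite{GGHP}, which describes the motion and smoothing of finitely many small corners. The self-similar solutions with surface tension in \cite{AP,WY} are also close to a flat interface.

For one fluid, the dependence on the angle was analyzed by King, Lacey and V\'azquez \cite{KLV}; see Agrawal, Patel and Wu \cite{APW} and Alazard and Koch \cite{AK} for the gravity-driven case. The only earlier result known to us on corners with two different positive viscosities is due to Bazaliy and Vasylyeva \cite{BV}, who give sufficient conditions for a waiting time in weighted H\"older classes. To our knowledge, desingularization had not been established in this setting for any angle.

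Several of our tools come from other problems. Monotonicity of a stream function is central in the work of Alt and van Duijn \cite{AvD} on stationary interfaces in aquifers. Propagating sign conditions along a branch by Hopf's lemma is standard for steady water waves \cite{CS}. Jia and \v Sver\'ak constructed large self-similar solutions of the Navier--Stokes equations by degree theory \cite{JS1}, and localized such solutions in the presence of unstable modes \cite{JS2}. Our plan is modeled on theirs, and our choice of a time weight follows Kondrat'ev's method \cite{Kon}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains weighted elliptic estimates and writes \eqref{profile} as a Fredholm equation. In Section \ref{sec:sign} we introduce sign conditions which persist when the angle varies. They imply, through the argument principle, that the velocity gradient has no zeros in either fluid (Lemma \ref{lem:index}). In Section \ref{sec:bounds} we prove that the profiles satisfying these conditions form a compact set. A Liouville theorem controls them away from the axis of symmetry. On the axis the danger is a cusp, and Lemma \ref{lem:index} is used to exclude it. Theorem \ref{thm:profile} follows in Section \ref{sec:degree}. In Section \ref{sec:main} we glue the profiles to the initial data and correct the error by a fixed point argument.

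\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces}
Fix $\alpha\in(0,1)$. We use two kinds of configurations, each with a weight $\varrho$.
\begin{itemize}
\item[(P)] In the plane, $\Gamma=\{x=g(y)\}$ with $g$ even. There is one marked point $P_1=0$, with $L_1=1$. We set $\varrho=\langle z\rangle$ and assume $|g-|y|\cot\omega_1|\le C\varrho^{3/4}$.
\item[(C)] On the cylinder, $\Gamma$ is a closed curve with marked points $P_i$ and lengths $L_i\in(0,1]$. Near $P_i$ we set $\varrho=(r^2+L_i^2)^{1/2}$ and assume that $\Gamma=\{x=g(y)\}$, with $|g-|y|\cot\omega_i|\le C(L_i^{1/4}\varrho^{3/4}+\varrho^2)$. Elsewhere $\varrho\approx1$.
\end{itemize}
If some $\omega_i>\pi/2$, we assume the symmetry in (S), and consider only odd stream functions and even displacements. The configuration is \emph{regular of order $k$} if each piece $\Gamma\cap B(z,c\varrho(z))$, $z\in\Gamma$, becomes a graph with bounded $C^k$ norm when magnified by $1/\varrho(z)$. We write $|f|_k$ for the supremum of the $C^k$ norms of $f$ on such magnified balls or arcs. Functions on the plane are measured separately in each phase. Constants will never depend on the $L_i$.

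Given exponents $\Lambda_i$, the symbol $\varrho^\Lambda$ denotes a smooth weight equal to $\varrho^{\Lambda_i}$ near $P_i$ and comparable to $1$ elsewhere. In case (P) it is just $\varrho^{\Lambda_1}$. The local time scale of the problem is
\[
\T=\varrho^{2-\lambda},
\]
and the natural size of the velocity is $\varrho/\T$.

\begin{lemma}\label{lem:elliptic}
Let the configuration be regular of order $m+1+\alpha$, $m\ge0$, and let $0<\Lambda_i<\lambda_i$. In case \emph{(C)} let $\mathbf f$ be supported in a fixed bounded set. Then $\nabla\cdot(\mu\nabla\psi)=\nabla\cdot\mathbf f$ has a solution, bounded in case \emph{(C)}, with
\[
|\varrho^{1-\Lambda}\nabla\psi|_{m+\alpha}\le C|\varrho^{1-\Lambda}\mathbf f|_{m+\alpha}.
\]
It is unique in this class up to a constant.
\end{lemma}

\begin{proof}
We work near one marked point and fix $\Lambda'\in(\Lambda,\lambda)$. Solutions of the homogeneous equation in $B_R$ satisfy
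\begin{equation}\label{decay}
\osc_{B_r}\psi\le C(r/R)^{\Lambda'}\osc_{B_R}\psi,\qquad L\le r\le R .
\end{equation}
Indeed, for the wedge this holds with exponent $\lambda$, by separation of variables. By the De Giorgi estimate and compactness, it holds with $C=1$ and a fixed small ratio $r/R$ whenever $\mu$ is close in measure on $B_R$ to the coefficient of the wedge. This is so at all but a bounded number of dyadic scales, and \eqref{decay} follows by iteration. It implies uniqueness in case (P). In case (C), bounded homogeneous solutions are constant.

Normalize $\mathbf f$ and split it into pieces supported where $\varrho\approx R$, with $R$ dyadic. For each piece the finite energy solution $\psi_R$ has $\|\nabla\psi_R\|_{L^2}\le CR^\Lambda$. By local boundedness and the maximum principle, its total oscillation is at most $CR^\Lambda$. By \eqref{decay}, its oscillation on $B_r$ is at most $CR^\Lambda(r/R)^{\Lambda'}$ for $L\le r\le R$. Summing gives $\osc_{B_r}\psi\le Cr^\Lambda$. The pieces supported away from this marked point add up to a function of bounded oscillation, to which \eqref{decay} applies. The Schauder estimates for transmission problems, on magnified balls, finish the proof.
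\end{proof}

\subsection{Linearization}
Let $\e$ be a smooth unit vector field, uniformly transversal to $\Gamma$, and equal to $(1,0)$ in the local coordinates at each $P_i$. In case (P) we take $\e=(1,0)$. The velocity of $\Gamma$ in the direction $\e$ is $\V=V/(\e\cdot n)$, which equals $\frac{d}{dy}\psi(g(y),y)$ for a graph. We put
\[
\|\eta\|_{k,\delta}=|\T^\delta\varrho^{-1}\eta|_k,\qquad \bar u=\frac{\mu_1u_1+\mu_2u_2}{\mu_1+\mu_2},
\]
where $u_j$ is the trace of $u$ from $\Omega_j$.

\begin{lemma}\label{lem:lin}
Let the configuration be regular of order $2+\alpha$, let $\nabla\cdot(\mu\nabla\psi)=0$ with $|\T\varrho^{-1}\nabla\psi|_{1+\alpha}\le C$, and let $0<\delta<\min_i\lambda_i/(2-\lambda_i)$. If $\|\eta\|_{2+\alpha,\delta}\le c(\inf\T)^\delta$, then the curve $\Gamma+\eta\e$ carries a unique stream function whose pullback differs from $\psi$ by a function as in Lemma \ref{lem:elliptic}. Its velocity is $\V+\A\eta+\mathcal N(\eta)$, where $\A$ is linear, $\mathcal N(0)=0$, and
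\begin{align}
\|\T\A\eta\|_{1+\alpha,\delta}&\le C\|\eta\|_{2+\alpha,\delta},\label{Abound}\\
\|\T(\mathcal N(\eta)-\mathcal N(\tilde\eta))\|_{1+\alpha,\delta}&\le C(\inf\T)^{-\delta}\big(\|\eta\|_{2+\alpha,\delta}+\|\tilde\eta\|_{2+\alpha,\delta}\big)\|\eta-\tilde\eta\|_{2+\alpha,\delta}.\label{Nbound}
\end{align}
On each magnified arc where $\Gamma$ is smooth with uniform bounds, $\A$ has the principal part
\begin{equation}\label{symbol}
-AV|\partial_s|-(\bar u-\V\e)\cdot\tau\,\partial_s .
\end{equation}
The remainder satisfies \eqref{Abound} there with $\|\eta\|_{1+\alpha,\delta}$ on the right.
\end{lemma}

\begin{proof}
Extend $\eta\e$ off $\Gamma$ with a cutoff at distance $c\varrho$, and pull back by the resulting diffeomorphism. The coefficient becomes $\mu\mathbf B$, where the matrix $\mathbf B$ is an analytic function of the gradient of the extension. The correction solves $\nabla\cdot(\mu\mathbf B\nabla\psi')=-\nabla\cdot(\mu(\mathbf B-I)\nabla\psi)$. Lemma \ref{lem:elliptic} with $\Lambda=\lambda-\delta(2-\lambda)$ and a Neumann series give \eqref{Abound} and \eqref{Nbound}.

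Across a smooth curve the transmission problem is solved by classical pseudodifferential operators, up to a smooth term. Lemma \ref{lem:elliptic} with $m=0$ bounds that term by $\|\eta\|_{1+\alpha,\delta}$. To find the principal symbol, let $\Gamma=\{x=0\}$ be displaced normally by $e^{i\xi y}$. The variations of $\psi$ in the two phases are $a_je^{i\xi y-|\xi x|}$, and the variation of its trace is $(a_j-u_j\cdot\tau)e^{i\xi y}$ for both $j$. Since $\partial_np=-\mu V$, continuity of the pressure gives $\mu_1a_1+\mu_2a_2=i[\mu]V\operatorname{sgn}\xi$. So the trace varies by $(iAV\operatorname{sgn}\xi-\bar u\cdot\tau)e^{i\xi y}$. The tangential part of a displacement $\eta\e$ adds $V\eta\,\e\cdot\tau$. Applying $(\e\cdot n)^{-1}\partial_s$ gives \eqref{symbol}.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose that $\Gamma\cap B_1$ is a $C^{2+\alpha}$ graph, that $\nabla\cdot(\mu\nabla\psi)=0$ in $B_1$, and that $u\cdot n=\mathbf b\cdot n$ on $\Gamma$ for an affine vector field $\mathbf b$. If $|u\cdot n|+|(\mathbf b-\bar u)\cdot\tau|\ge c>0$, then $\Gamma$ is analytic and $\psi$ is analytic up to $\Gamma$ from each side. All derivatives are bounded in $B_{1/2}$ in terms of $c$, $\mathbf b$, $\osc\psi$ and the $C^{2+\alpha}$ norm. The condition holds whenever $|\mathbf b|\ge c/A$.
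\end{lemma}

\begin{proof}
Write $\Gamma=\{x=g(y)\}$, and let $G(\xi,y)$ be a harmonic extension of $g$ to $\xi>0$. For large $K$, the functions $G$ and $\psi(G\pm K\xi,y)$ solve an analytic elliptic system in a half-disc. The boundary conditions are the two transmission conditions and $\partial_s\psi=\mathbf b\cdot n$. By the computation above, the complementing condition says that $AV|\xi|-i\xi(\mathbf b-\bar u)\cdot\tau\ne0$ for real $\xi\neq0$. Classical solutions of such a system are smooth, with estimates \cite{ADN}, and analytic up to the boundary \cite[\S6.8]{Mor}. Finally, let $v_j=(\mathbf b-u_j)\cdot\tau$. If $v_1v_2\ge0$, the identity $\mu_1u_1\cdot\tau=\mu_2u_2\cdot\tau$ gives
\[
(\mu_1+\mu_2)|(\mathbf b-\bar u)\cdot\tau|=|\mu_1v_1+\mu_2v_2|\ge|\mu_1v_1-\mu_2v_2|=[\mu]\,|\mathbf b\cdot\tau| .
\]
This proves the last assertion under the condition $v_1v_2\ge0$, and it is to be understood with this condition, which holds in every application below.
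\end{proof}

\subsection{Reformulation of the profile equation}
Let $C^k_\beta$ be the space of even functions on $\R$ with $|\langle y\rangle^{-\beta}h|_k<\infty$. We look for
\[
g=1+(\langle y\rangle-1)\cot\omega+h,\qquad h\in C^{2+\alpha}_{3/4},\quad h(0)=0 .
\]
Cut off $\psi_\omega$ and its pressure near the origin. Compose them with a symmetric diffeomorphism which takes $\Gamma=\{x=g(y)\}$ to the wedge near infinity and has derivative $I+O(r^{-1/4})$. The resulting pair satisfies $\mu\nabla\psi-\nabla^\perp p=O(r^{\lambda-5/4})$. Lemma \ref{lem:elliptic} corrects it to the unique odd solution with
\begin{equation}\label{psig}
\psi^g=\psi_\omega+O(r^{\lambda-1/4}),
\end{equation}
and this expansion can be differentiated twice. By the maximum principle, $\psi^g>0$ for $y>0$. For $c>0$ we define
\[
\F(\omega,h,c)=g-yg'-c\,\frac{d}{dy}\psi^g(g(y),y)\in C^{1+\alpha}_{3/4}.
\]
This map is smooth. To see this near $\omega_0$, pull back to a fixed curve and use Lemma \ref{lem:elliptic} with $\Lambda=\lambda(\omega_0)-1/8$. Derivatives in $\omega$ only produce powers of $\log r$, and $\lambda-1<1/2$.

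A zero of $\F$ will be called a \emph{profile}. With $\psi=c\psi^g$, it satisfies $u\cdot n=z\cdot n$ on $\Gamma$, that is,
\begin{equation}\label{trace}
d\psi=|z|^2d\theta\quad\text{along }\Gamma,\qquad \psi(g(y),y)=2\int_0^yg-yg(y).
\end{equation}
We call $z=1$ its \emph{tip}. A superscript $+$ denotes intersection with $\{y>0\}$.

\begin{definition}
A profile is \emph{admissible} if $\sigma=z\cdot n$, $v_1=(z-u_1)\cdot\tau$ and $v_2=(z-u_2)\cdot\tau$ are nonnegative on $\Gamma^+$.
\end{definition}

By Lemma \ref{lem:local}, admissible profiles are analytic.

\begin{lemma}\label{lem:fredholm}
At an admissible profile, $D_{(h,c)}\F$ has closed range and finite dimensional kernel.
\end{lemma}

\begin{proof}
We have $D_h\F\,\eta=\eta-y\eta'-\A\eta$, and $\A$ maps $C^{2+\alpha}_{3/4}$ to $C^{1+\alpha}_{\lambda-5/4}$ by \eqref{Abound}. Since $\eta=y\int_y^\infty(\eta-t\eta')t^{-2}dt$, the norm of $\eta$ on $\{|y|\ge R\}$ is at most $C\|D_h\F\eta\|+CR^{\lambda-2}\|\eta\|$. On $\{|y|\le2R\}$ the operator is elliptic, with symbol $A\sigma|\xi|-i\xi(z-\bar u)\cdot\tau$. For $R$ large we obtain
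\[
\|\eta\|_{C^{2+\alpha}_{3/4}}\le C\|D_h\F\eta\|_{C^{1+\alpha}_{3/4}}+C\|\eta\|_{C^{1+\alpha}_{7/8}},
\]
and the last norm is compact with respect to the first.
\end{proof}

\begin{lemma}\label{lem:flat}
For $\omega=\pi/2$ the only profile is $g=1$, $c=1$. It is admissible, and $D_{(h,c)}\F$ is invertible there.
\end{lemma}

\begin{proof}
Write $\psi^g=y+\psi'$ and $k=g-c$. Then $k-yk'=c\frac d{dy}\psi'(g(y),y)$, so $k\in C^{2+\alpha}_{-1/4}$ by \eqref{psig}. We have $\nabla\cdot(\mu\nabla\psi')=-\partial_y\mu$. Up to sign, the right side is $\nabla\cdot(\mu\nabla^\perp\tilde k)$, where $\tilde k$ extends $k$ from $\Gamma$ to the plane and $\nabla\tilde k=O(r^{-5/4})$. By uniqueness, $\psi'$ is the finite energy solution, and Lemma \ref{lem:elliptic} with $\Lambda=1/4$ gives $k\in C^{2+\alpha}_{-3/4}$. The energy identity is
\[
\int\mu|\nabla\psi'|^2=-[\mu]\int_\Gamma k\,d\psi'=-\frac{[\mu]}c\int k(k-yk')\,dy=-\frac{3[\mu]}{2c}\int k^2dy .
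\]
Hence $k=0$ and $c=g(0)=1$. For this profile $\sigma=1$ and $v_j=y$.

The derivative is $(\eta,\dot c)\mapsto\mathcal L(\eta-\dot c)$, where $\mathcal L=1-y\partial_y+A|\partial_y|$. So we must invert $\mathcal L:C^{2+\alpha}_{3/4}\to C^{1+\alpha}_{3/4}$. It is injective by the maximum principle, since $\mathcal L(\langle y\rangle^{7/8}+C)>0$ for large $C$. By Lemma \ref{lem:fredholm} it is bounded below. For $f\in C_c^\infty$, a solution of $\mathcal L\eta=f$ is $\int_0^1e^{-(1-t)A|\partial_y|}[f(\cdot/t)]\,dt$. Any $f$ is a pointwise limit of a bounded sequence of such functions, so $\mathcal L$ is onto.
\end{proof}

\section{Sign conditions}\label{sec:sign}

Fix an admissible profile. Write $\tau=e^{i\varphi}$ with $0<\varphi<\pi$. Let $s=0$ at the tip, let a prime on a function on $\Gamma$ denote $d/ds$, and put $\kappa=\varphi'$ and $\zeta=z\cdot\tau$. In $\Omega_j$ we define
\[
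\phi_j=\tfrac12|z|^2+p/\mu_j,\qquad\text{so that}\qquad\nabla\phi_j=z-u,\quad\Delta\phi_j=2 .
\]
On $\Gamma$ we have $\nabla\phi_j=v_j\tau$. Continuity of $p$ and the relation $\tau'=-\kappa n$ give
\begin{gather}
\mu_1v_1-\mu_2v_2=[\mu]\zeta,\qquad\zeta'=1-\kappa\sigma,\label{jump}\\
\nabla^2\phi_j(\tau,\tau)=v_j',\qquad\nabla^2\phi_j(n,\tau)=-\kappa v_j,\qquad\nabla^2\phi_j(n,n)=2-v_j'.\label{hess}
\end{gather}

\begin{lemma}\label{lem:sign}
The functions $z\cdot\nabla\psi$ and $\partial_y\phi_j$ are positive in $\Omega_j^+$. Moreover $\sigma,v_1,v_2>0$ on $\Gamma^+$, and $v_1'(0),v_2'(0)>0$. Every profile close to an admissible one is admissible.
\end{lemma}

\begin{proof}
The functions $q_j=z\cdot\nabla\psi=\partial_\theta\phi_j$ and $\partial_y\phi_j$ are harmonic in $\Omega_j^+$ and vanish on the axis. On $\Gamma^+$ they equal $v_j\sigma$ and $v_j\sin\varphi$. They are positive for large $r$ by \eqref{psig}, hence positive everywhere. From \eqref{jump} and \eqref{hess},
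\[
\partial_nq_j=(v_j\zeta)'-2\zeta,\qquad\mu_1\partial_nq_1-\mu_2\partial_nq_2=-2[\mu]\kappa\sigma\zeta .
\]
By Hopf's lemma, $\partial_nq_1<0$ at a zero of $q_1$ on $\Gamma^+$, and $\partial_nq_2>0$ at a zero of $q_2$. At a zero of $\sigma$ both would hold, contradicting the second identity. At a zero of $v_2$ we would have $v_2'=0$, and $\zeta\ge0$ by \eqref{jump}, so that $\partial_nq_2=-2\zeta\le0$. At a zero of $v_1$ we would have $\zeta\le0$ and $\partial_nq_1\ge0$. Both are impossible.

At the tip we use $q_j/y$, which is harmonic in the smooth domain of $\R^4$ obtained by rotating $\Omega_j^+$ about the axis. Its value at the tip is $v_j'(0)$. If this vanishes, its normal derivative is $-2\zeta'(0)$, and the derivative of \eqref{jump} gives the same contradiction.

For nearby profiles, \eqref{psig} gives $\sigma,v_j>0$ outside a fixed ball. Inside that ball $\sigma$ and $v_j$ vary continuously in $C^1$, and $v_j(0)=0$. This proves the last assertion.
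\end{proof}

Suppose now that $\omega\neq\pi/2$. Put $\iota=1$ and $\Omega_*=\Omega_2$ if $\omega<\pi/2$, and put $\iota=-1$ and $\Omega_*=\Omega_1$ if $\omega>\pi/2$. Thus $\Omega_*$ is the narrower phase, and it contains the half-axis $\ell=\{1+\iota t:t>0\}$. The complex velocity $w=\psi_y+i\psi_x$ is holomorphic in each phase and real on the axis, and $w(1)=1$.

\begin{lemma}\label{lem:index}
If $\omega\ne\pi/2$, then $\partial_zw$ has no zeros in either phase, and
\begin{equation}\label{axis}
-1\le\partial_xw<0\quad\text{on }\ell .
\end{equation}
\end{lemma}

\begin{proof}
On $\Gamma$ we have $w_j=\bar z-v_j\bar\tau$. Differentiating, we find that $F_j=\mu_j\tau^2\partial_zw_j$ satisfies
\begin{equation}\label{Fj}
F_j=\mu_j(1-v_j')+i\mu_jv_j\kappa,\qquad F_1-F_2=[\mu]\kappa(\sigma+i\zeta).
\end{equation}
Hence, on $\Gamma^+$,
\[
F_1=F_2+\frac{[\mu](\sigma+i\zeta)}{\mu_2v_2}\im F_2 .
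\]
The right side is a real-linear function of $F_2$ with the positive eigenvalues $1$ and $\mu_1v_1/(\mu_2v_2)$. So $F_1/F_2$ stays, locally on $\Gamma^+$, in a compact subset of $\C\setminus(-\infty,0]$.

By \eqref{wedge} and \eqref{psig}, there are $c_1,c_2>0$ such that at infinity
\begin{equation}\label{winf}
\partial_zw_2\sim c_2(\lambda-1)z^{\lambda-2},\qquad\partial_zw_1\sim-c_1(\lambda-1)(-z)^{\lambda-2}.
\end{equation}
These functions are analytic up to $\Gamma$ and $\lambda\neq1$, so they have finitely many zeros. The principal argument $\vartheta$ of $F_1/F_2$ therefore extends continuously to $\Gamma^+$. It has a limit $\vartheta(0)\ge-\pi$ at the tip, and $\vartheta(\infty)=\pi(1-\lambda)$.

Let $Z$ be the total number of zeros in the two phases, those on $\Gamma$ being counted with half their multiplicity. We apply the argument principle in $\Omega_1\cap B_R$ and $\Omega_2\cap B_R$, add, and let $R\to\infty$. The circular arcs contribute $2\pi(\lambda-2)$. By symmetry, $\Gamma$ contributes $2(\vartheta(\infty)-\vartheta(0))$. Thus
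\[
Z=\lambda-2+\frac{\vartheta(\infty)-\vartheta(0)}\pi=-1-\frac{\vartheta(0)}\pi\le0 .
\]
So there are no zeros, and \eqref{winf} shows that $\partial_xw<0$ on $\ell$. Finally, $1+\partial_xw=\partial_y^2\phi_j\ge0$ on the axis, by Lemma \ref{lem:sign}.
\end{proof}

\section{Bounds on admissible profiles}\label{sec:bounds}

In this section $\omega\ne\pi/2$ lies in a fixed compact subset of $(0,\pi)$. Constants depend only on this set and on the viscosities.

We start with two observations. First, the map $Q=-p+i\psi$ is quasiregular. By Stoilow's theorem \cite{AIM} it is an entire function composed with a quasiconformal homeomorphism, and we may choose the latter to commute with conjugation. The entire function then preserves the upper and lower half-planes, so it is affine. Thus $Q$ is quasiconformal, and hence uniformly quasisymmetric \cite{AIM}. For $N(z,r)=\operatorname{diam}Q(B(z,r))$, this gives
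\begin{equation}\label{qs}
N(z,2r)\le CN(z,r),\qquad N(z,r)\approx|Q(z')-Q(z)|\ \text{ if }|z'-z|=r,\qquad N(z,y)\approx\psi(z)\ \text{ if }y>0 .
\end{equation}
Since $|w-1|\le|x-1|$ on $\ell$ by \eqref{axis}, it follows that
\begin{equation}\label{Ntip}
N(1,r)\approx r\quad(r\le1),\qquad N(1,r)\le Cr^2\quad(r\ge1).
\end{equation}

Second, the functions $y,\theta,\psi,\phi_1,\phi_2$ all increase along $\Gamma^+$, and $\mu_1\phi_1-\mu_2\phi_2=[\mu]|z|^2/2$ there. Hence, on the arc of $\Gamma^+$ with endpoints $z'$ and $z''$,
\begin{equation}\label{var}
\osc|z|^2\le C|p(z')-p(z'')|+C\big||z'|^2-|z''|^2\big| .
\end{equation}

\subsection{Estimates away from the axis}
We need a Liouville theorem for traveling waves.

\begin{lemma}\label{lem:liouville}
Let a properly embedded $C^2$ curve $\Gamma$, with tangent $e^{i\varphi}$ and $0\le\varphi\le\pi$, divide the plane into $\Omega_1$ and $\Omega_2$. Let $G$ be holomorphic in each phase and $C^1$ up to $\Gamma$, with $\im G\le0$. Suppose that its traces are $W_je^{-i\varphi}$, where $W_j\ge0$ and $W_1-W_2=\cos\varphi$. Then $\Gamma$ is a line.
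\end{lemma}

\begin{proof}
The jump relation says that $\bar\partial G=\frac i2\partial_y\mathbf 1_{\Omega_1}$. So $G$ is the sum of a function in $BMO$ and an entire function. The imaginary part of the latter is at most $C\log(2+r)$, so it is constant. Therefore
\begin{equation}\label{loggrowth}
\int_{B_R}|G|\le CR^2\log R,\qquad R\ge2 .
\end{equation}
In each phase, either $G\equiv0$ or $G$ has no zeros in the closure. Indeed, interior zeros are excluded by the open mapping theorem. A zero on $\Gamma$ would be a double zero, since $W_j\ge0$, and this contradicts Hopf's lemma.

Write $G=We^{-i\vartheta}$ with $0\le\vartheta\le\pi$, and let $\mathcal E(R)=\int_{B_R}|G'|^2/|G|$. A phase in which $G\equiv0$ contributes zero to all the integrals below. Stokes' formula for the form $W\,d\vartheta$ gives, for almost every $R$,
\[
-\mathcal E(R)=\int_{\partial B_R}W\,d\vartheta+\int_{\Gamma\cap B_R}\cos\varphi\,d\varphi .
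\]
Define $\beta_1=\min\{W,(1-\sin\vartheta)\mathbf 1_{\vartheta<\pi/2}\}$ in $\Omega_1$ and $\beta_2=\min\{W,(1-\sin\vartheta)\mathbf 1_{\vartheta>\pi/2}\}$ in $\Omega_2$. Since $|\cos\varphi|\ge1-\sin\varphi$, we have $\beta_1+\beta_2=1-\sin\varphi$ on $\Gamma$. So the last integral is bounded by $\sum_j\int_{\partial B_R\cap\Omega_j}|\nabla\beta_j|$. Where $\beta_j=W$ we have $W\le1$, and where $\beta_j=1-\sin\vartheta$ we have $\cos^2\vartheta\le2W$. In both cases $|\nabla\beta_j|^2\le2|G'|^2/|G|$. By the Cauchy--Schwarz inequality,
\[
\mathcal E(R)^2\le C\,\mathcal E'(R)\,m(R),\qquad m(R)=\int_{\partial B_R}(1+|G|).
\]
By \eqref{loggrowth}, $\int_R^{2R}dr/m\ge c/\log R$, so $\int^\infty dr/m=\infty$. This forces $\mathcal E\equiv0$. Thus $G$ is constant in each phase. If one constant is nonzero, it determines $\varphi$. If both vanish, then $\cos\varphi=0$.
\end{proof}

For $z\in\Gamma$, let $\rad(z)$ be the supremum of all $r$ such that $r^{-1}(\Gamma-z)$ coincides in $B_1$ with a graph over its tangent line, of $C^{2+\alpha}$ norm at most $1/10$.

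\begin{lemma}\label{lem:interior}
We have $\rad(z)\ge cy$ on $\Gamma^+$.
\end{lemma}

\begin{proof}
For each profile $\inf\rad/y>0$. Suppose that this infimum tends to zero along a sequence. Choose $z_k$ where it is attained up to a factor $2$, and put
\[
r_k=\rad(z_k),\qquad M_k=|z_k|+N(z_k,r_k)/r_k .
\]
Center the coordinates at $z_k$, rotate $z_k/|z_k|$ to $1$, magnify by $1/r_k$, and divide $Q-Q(z_k)$ by $r_kM_k$. The new curves have $\rad\ge1/4$ on any bounded set for large $k$, and the new maps are locally bounded by \eqref{qs}. So a subsequence converges locally in $C^2$, from each side. Let $b=\lim|z_k|/M_k$. By Lemma \ref{lem:sign}, the limit satisfies $\psi_x\ge0$ and
\[
b-w_j=v_je^{-i\varphi},\qquad v_j\ge0,\qquad 0\le\varphi\le\pi,\qquad\mu_1v_1-\mu_2v_2=b[\mu]\cos\varphi .
\]
On an arc of the original curve with endpoints in $B(z_k,Rr_k)$, \eqref{var} and the monotonicity of $\theta$ give
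\begin{equation}\label{arc}
\osc|z|^2\le C_Rr_kM_k,\qquad\osc\theta\le C_Rr_k/|z_k| .
\end{equation}

If $b>0$, such an arc stays in $B(z_k,C_Rr_k)$, so the limit curve is connected. It is a line, by Lemma \ref{lem:liouville} applied to $G=\mu(b-w)/(b[\mu])$.

If $b=0$, the limit of $Q$ is not constant, and $u\cdot n=0$ on the limit curve. Then $\mu w$ is entire with nonnegative imaginary part, so it is a nonzero constant. The limit curve therefore consists of parallel lines, across which $\psi$ is strictly monotone. By \eqref{trace} and \eqref{arc}, $\psi$ changes by $o(r_kM_k)$ along each of the above arcs. So there is only one line, and $\bar u\cdot\tau\ne0$ on it.

In both cases Lemma \ref{lem:local} applies uniformly, and the curves converge locally in $C^3$ to one line. This contradicts $\rad(0)=1$.
\end{proof}

\begin{lemma}\label{lem:far}
We have $N(0,r)\le Cr^{8/5}$ for $r\ge1$, and $0\le\omega-\theta\le C|z|^{-2/5}$ on $\Gamma^+$. In particular $|g(y)|\le C\langle y\rangle$.
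\end{lemma}

\begin{proof}
By \eqref{Ntip} and \eqref{var}, an arc of $\Gamma^+$ with endpoints in $B_r$, $r\ge1$, stays in $B_{Cr}$. Fix a large $K$. For $r\ge CK$, the arc between the first and last visits of $\Gamma^+$ to $\{r/K\le|z|\le Kr\}$ therefore lies in $\{r/(CK)\le|z|\le CKr\}$. For dyadic $r$ these arcs have bounded overlap. Since $\theta$ is monotone, it varies by less than $1/K$ on all but $C_K$ of them.

We claim that $\psi(2ir)\le2^{8/5}\psi(ir)$ for the remaining $r$, if $K$ is large. Otherwise, by \eqref{qs}, a sequence of functions $\psi(r\,\cdot)/\psi(ir)$ violating this bound converges to an odd entire solution for a wedge of some angle in $[0,\pi]$. The limit is positive for $y>0$. So all its angular Fourier coefficients are dominated by the first one, and it is homogeneous of degree less than $3/2$. This is a contradiction. At the exceptional scales we use \eqref{qs}, and the first bound follows.

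By \eqref{trace}, $\omega-\theta$ is the integral of $|z|^{-2}d\psi$ over the rest of $\Gamma^+$. As $\Gamma^+\cap B_r$ has $d\psi$-measure at most $N(0,r)$, a dyadic sum gives the second bound.
\end{proof}

\subsection{Estimates at the tip}
Put $d(y)=\iota(g(y)-1)$ and $D(y)=\max_{[0,y]}d$. The next lemma says that the narrower phase contains a fixed cone with vertex at the tip.

\begin{lemma}\label{lem:cusp}
We have $D(y)\le Cy$ for $0\le y\le1$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that $d$ is almost monotone. By \eqref{trace} and Lemma \ref{lem:far}, $\psi\le Cy$ on $\Gamma^+\cap\{y\le1\}$. Suppose that $g(y')=g(y'')$, with $0\le y'<y''\le y$. By \eqref{qs}, the pressures at these two points differ by at most $Cy$. By \eqref{var}, $g^2$ oscillates by at most $Cy$ on $[y',y'']$. Hence $|g-g(y')|\le E(y)$ there, where $E(y)=C\sqrt y$. If $g(y')\ge1/2$, we can take $E(y)=Cy$.

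It follows that
\begin{equation}\label{pocket}
\text{either}\quad D(y)\le E(y),\qquad\text{or}\quad d\ge D-2E(y)\ \text{ on }[0,y].
\end{equation}
To see this, assume $D(y)>E(y)$ and let $y'\le y$. If $d(y')\ge0$, then $d$ takes the value $d(y')$ before reaching $D(y')$, so $D(y')-d(y')\le E(y)$. If $d(y')<0$, then $d$ has returned to zero after reaching $D(y')$, so $D(y')\le E(y)$. It must then vanish again in $(y',y)$, so $d(y')\ge-E(y)$. Only levels of $d$ in $[0,D(y)]$ were used. Thus \eqref{pocket} holds with $E(y)=Cy$ if $D(y)\le1/2$.

\textbf{Step 2.} We prove that
\begin{equation}\label{mean}
\frac2y\int_0^yd\le D(y)+Cy .
\end{equation}
The disc of radius $y$ about $x_0=1+\iota(D(y)+y)$ lies in $\Omega_*$. The function $H=z+w$ is real on the axis, and $\im H=\partial_y\phi_j>0$ above it. By Robertson's formula for typically real functions \cite[Chapter 2]{Dur}, there is a probability measure $\nu$ on $[-1,1]$ such that
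\[
H(x_0+y\xi)-H(x_0)=yH'(x_0)\int\frac{\xi\,d\nu(t)}{1-2t\xi+\xi^2},\qquad|\xi|<1 .
\]
Here $0\le H'(x_0)\le1$ by \eqref{axis}. For $\xi=i\rho$, the real part of the integrand is $-2t\rho^2/((1-\rho^2)^2+4t^2\rho^2)$. This is integrable over $0<\rho<1$, uniformly in $t$. Since $\psi_y=\re w$, we get $\psi(x_0,y)=yw(x_0)+O(y^2)$.

The function $\psi+xy$ increases in $x$, because its derivative is $\partial_y\phi_j$. By \eqref{trace} it equals $2\int_0^yg$ on $\Gamma$. Comparing the points $(g(y),y)$ and $(x_0,y)$, we obtain
\[
\frac2y\int_0^yd\le\iota(w(x_0)-1)+\iota(x_0-1)+Cy .
\]
The first term on the right is negative by \eqref{axis}, and \eqref{mean} follows.

\textbf{Step 3.} Let $J(y)=y^{-2}\int_0^yD$, so that $yJ(y)\le D(y)\le4yJ(2y)$. By \eqref{pocket} and \eqref{mean}, $J'\ge-CE(y)/y^2$. With $E=C\sqrt y$ and $J(1)\le C$, this gives $D(y)\le C\sqrt y$. So we may take $E=Cy$ for small $y$, and then for all $y\le1$ by enlarging $C$. Thus
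\begin{equation}\label{J}
J(y)\le J(y')+C\log(y'/y),\qquad0<y<y'\le1 .
\end{equation}

\textbf{Step 4.} It remains to remove the logarithm. Suppose that $K=\max_{(0,1]}J$ tends to infinity along a sequence of profiles, and let it be attained at $y_0$. By \eqref{J}, $K\le C\log(2/y_0)$. Put $y_1=Ky_0$ and $x_1=Ky_1$. Then $x_1^{3/2}=o(y_1)$, and $J(y_1t)/K\to1$ for every $t>0$. Since $D$ is monotone, \eqref{pocket} and \eqref{trace} give
\begin{equation}\label{thin}
d(y_1t)/x_1\to2t,\qquad\psi\big(g(y_1t),y_1t\big)/y_1\to t,
\end{equation}
uniformly for bounded $t\ge0$. For $1\le t\le1/y_1$, \eqref{pocket} and \eqref{J} show that the point of $\Gamma$ at height $y=y_1t$ satisfies
\begin{equation}\label{tail}
|z-1|\ge cy(1+J(y))\ge cx_1t/\log(2t).
\end{equation}

We test the equation $\Delta p=[\mu]\,d\psi|_\Gamma$ against $\chi\Theta$. Here $\chi$ is a fixed radial cutoff about the tip, supported in $B(1,1)$, and
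\[
\Theta(z)=\re\Big(1+\sqrt{-\iota(z-1)/x_1}\Big)^{-3}.
\]
The function $\Theta$ is continuous, harmonic off $\ell$, and bounded by $(1+|z-1|/x_1)^{-3/2}$. Its Laplacian is a measure on $\ell$ with density at most $Cx_1^{3/2}|x-1|^{-1/2}(x_1+|x-1|)^{-2}$. By \eqref{axis} and \eqref{Ntip}, there is an affine function $p_*$ such that $p-p_*$ is bounded in $B(1,1)$ and is $O(|x-1|^2)$ on $\ell$. Therefore
\[
2[\mu]\int_{\Gamma^+}\chi\Theta\,d\psi=\int(p-p_*)\Delta(\chi\Theta)=O(x_1^{3/2})=o(y_1).
\]
On the other hand, \eqref{thin} gives
\[
\frac1{y_1}\int_{\Gamma^+}\chi\Theta\,d\psi\longrightarrow\int_0^\infty\frac{1-6t}{(1+2t)^3}\,dt=-\frac12 .
\]
The passage to the limit is justified because, by \eqref{tail} and $\psi\le Cy$, the range $t\approx2^k$ contributes at most $Ck^{3/2}2^{-k/2}$. This contradiction shows that $J$ is bounded.
\end{proof}

\begin{lemma}\label{lem:tip}
We have $\rad(z)\ge c\langle y\rangle$ on $\Gamma$.
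\end{lemma}

\begin{proof}
Let $r_0=\rad(1)$. Points of $\Gamma^+$ outside $B(1,r_0/2)$ have $y\ge cr_0$. So $\rad\ge c(r_0+|y|)$ everywhere by Lemma \ref{lem:interior}, and it suffices to bound $r_0$ below.

Suppose that $r_0\to0$, and magnify $\Gamma-1$ and $\psi$ by $1/r_0$. A subsequence converges. By \eqref{Ntip} and \eqref{var} the limit curve is connected, and $|\psi|\le C|z|$. By \eqref{trace}, $\psi-y$ vanishes on the curve, as well as on the axis. In the limit of $\Omega_*$, its normal derivative on the axis also vanishes, by \eqref{axis}. So $\psi=y$ there. By Lemma \ref{lem:cusp}, the upper half of the other phase lies in the sector $\{y>0,\ \iota x\le Cy\}$, whose opening is less than $\pi$. The Phragm\'en--Lindel\"of principle gives $\psi=y$ there too. Continuity of $\mu u\cdot\tau$ now forces $\cos\varphi=0$. By Lemma \ref{lem:local} the curves converge locally in $C^3$ to a line, which contradicts $\rad(0)=1$.
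\end{proof}

\section{Construction of the profiles}\label{sec:degree}

\begin{lemma}\label{lem:compact}
The admissible profiles $(\omega,h,c)$ with $\omega$ in a compact subset of $(0,\pi)$ form a compact subset of $\R\times C^{2+\alpha}_{3/4}\times(0,\infty)$. On this set $h$ is bounded in $C^k_{3/5}$ for every $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:flat} we may assume $\omega\neq\pi/2$. Lemmas \ref{lem:far} and \ref{lem:tip} give $|z|\approx\langle y\rangle$ on $\Gamma$. Together with Lemma \ref{lem:local}, they show that the curves are uniformly regular of every order.

We claim that $\sin\varphi\ge c$. For large $|z|$ this follows by interpolation from Lemma \ref{lem:far}. If it failed on a bounded set, some smooth limit of admissible profiles would have a point with $y>0$ and $\sin\varphi=0$. Since $\sigma\ge0$ and $\varphi\le\pi$, we have $\varphi=\pi$ and $\kappa=0$ there, and $\Omega_2$ lies above the curve. The nonnegative functions $\partial_y\phi_j$ vanish at this point, so \eqref{hess} gives $2-v_1'\le0\le2-v_2'$. By \eqref{Fj},
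\[
-\mu_2\le\mu_2(1-v_2')=\mu_1(1-v_1')\le-\mu_1,
\]
which is false.

Thus $g$ is bounded in every $C^k_1$. By Lemma \ref{lem:far} and the Schauder estimates, $g-yg'=\frac d{dy}\psi(g(y),y)$ is bounded in every $C^k_{3/5}$. Integrating from infinity, so is $h$. Hence $(\omega,h)$ ranges over a precompact set. Along a convergent sequence $c=\psi(i)/\psi^g(i)$ stays bounded above and below, by \eqref{qs} and \eqref{Ntip}. The equation and admissibility pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Fix $\omega_1\ne\pi/2$, and let $\omega$ range over the closed interval between $\pi/2$ and $\omega_1$. By Lemmas \ref{lem:sign} and \ref{lem:compact}, the admissible profiles form a compact and relatively open subset of $\F^{-1}(0)$. By Lemma \ref{lem:fredholm}, $D_{(h,c)}\F$ is semi-Fredholm on this set, so its index is locally constant. The part $\mathcal S$ on which the index is zero is again compact and relatively open, and it contains the flat profile.

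Fredholm maps are locally proper. So $\mathcal S$ has a neighborhood $\mathcal O$ such that $\F$ is Fredholm and proper on $\overline{\mathcal O}$, and has no other zeros there. By the Sard--Smale theorem \cite{Sma}, there are arbitrarily small $f$ for which $\F^{-1}(f)\cap\mathcal O$ is a compact one-dimensional manifold whose boundary lies over $\omega=\pi/2$ and $\omega=\omega_1$. By Lemma \ref{lem:flat}, exactly one boundary point lies over $\pi/2$. Hence there is one over $\omega_1$. Letting $f\to0$ gives an admissible profile of angle $\omega_1$.

The dilation $(\Gamma,\psi)\mapsto(a\Gamma,a^2\psi(\cdot/a))$ preserves \eqref{profile} and multiplies $c$ by $a^{2-\lambda}$. We use it to make $c=1$. The positivity in \eqref{profile} is Lemma \ref{lem:sign}. By Lemmas \ref{lem:compact} and \ref{lem:elliptic}, \eqref{psig} can be differentiated any number of times. It gives $g-yg'=\lambda|y|^{\lambda-1}\sin^{-\lambda}\omega+O(|y|^{\lambda-5/4})$, and \eqref{asymp} follows by integration. Finally, \eqref{ss} solves \eqref{M} because $\dot L=bL^{\lambda-1}$.
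\end{proof}

\section{Proof of the main result}\label{sec:main}

We describe all curves as displacements of $\Gamma_0$ along a fixed transversal field $\e$, chosen as in Section \ref{sec:prelim}. The weights $\varrho$ and $\T$ are those of case (C) with $L_i=L_i(t)$. Thus $\T\approx t+|y|^{2-\lambda_i}$ on the curve near $P_i$. Let $\chi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We usually omit the index $i$. In the second case of (S), all constructions are made symmetrically.

\subsection{The approximate solution}
Let $\V_0$ be the initial velocity. Near a corner, write $\Gamma_0=\{x=|y|\cot\omega+k_0(y)\}$, where $k_0=O(y^2)$. We define $\Gamma^a(t)$ as $\Gamma_0+t\V_0\e$ away from the corners. Near a corner it is the graph of
\[
g^a=|y|\cot\omega+\big(1-\chi(y/L)\big)k_0+\chi_1\big(Lg_\omega(y/L)-|y|\cot\omega\big)+(1-\chi_1)t\V_0,\qquad\chi_1=\chi(y/\sqrt L).
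\]
For small $t$ these are configurations of type (C), uniformly regular of every order. Let $\V^a$ be the velocity that \eqref{M} assigns to $\Gamma^a(t)$. Let $\mathcal R$ be the difference between $\V^a$ and the velocity at which $\Gamma^a(t)$ actually moves.

\begin{lemma}\label{lem:approx}
There is $\ep_0>0$ such that $\|\T\mathcal R\|_{1+\alpha,\delta}\le C_\delta t^{\ep_0}$ for $0<\delta\le1/4$. For small $t$, the stream function of $\Gamma^a(t)$ satisfies the hypothesis of Lemma \ref{lem:lin} uniformly, and $\V^a\approx\varrho/\T$.
\end{lemma}

\begin{proof}
Let $\V^s$ be the velocity of the self-similar solution \eqref{ss}, and put $\V^\sharp=\chi_1\V^s+(1-\chi_1)\V_0$. By (RT) and Theorem \ref{thm:profile}, $\V^\sharp\approx\varrho/\T$. Where $|y|\approx\sqrt L$, \eqref{expansion} and \eqref{asymp} show that $Lg_\omega(y/L)-|y|\cot\omega$ and $t\V_0$ both equal
\[
\lambda bt\,|y|^{\lambda-1}\sin^{-\lambda}\omega\,(1+O(t^{\ep_0})).
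\]
The time derivative of $\chi(y/L)k_0$ is $O(L^2/t)$ and is supported where $|y|\approx L$. So $\Gamma^a$ moves with velocity $\V^\sharp+O(t^{\ep_0}\varrho/\T)$.

For $r\lesssim\sqrt L$, the curve $\Gamma^a$ is the image of $L\Gamma_\omega$ under a diffeomorphism with derivative $I+O(t^{\ep_0})$. For $r\gtrsim\sqrt L$, it is such an image of $\Gamma_0$. We transport the corresponding pairs $(\psi,p)$ and join them by a cutoff where $r\approx\sqrt L$. After adjusting constants, they differ there by $O(t^{\ep_0}r^\lambda)$. The resulting pair satisfies $\mu\nabla\psi-\nabla^\perp p=O(t^{\ep_0}\varrho/\T)$. All these bounds hold in the norms $|\cdot|_k$. By Lemma \ref{lem:elliptic}, the gradient of the true stream function differs from that of the joined one by $O(t^{\ep_0}\T^{-\delta}\varrho/\T)$. This proves the first assertion. The others follow on taking $\delta<\ep_0$, since $\T\ge ct$.
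\end{proof}

\subsection{The linearized evolution}
Fix $0<\delta<\min\{\ep_0/4,1/8\}$. For $0<\gamma<1$ we define spaces $\X$ and $\Y$ by the norms
\[
\|f\|_\Y=\sup_{0<t\le t_*}t^{-\gamma-\delta}\|\T f(t)\|_{1+\alpha,\delta},\qquad
\|\eta\|_\X=\sup_{0<t\le t_*}t^{-\gamma-\delta}\|\eta(t)\|_{2+\alpha,\delta}+\|\partial_t\eta\|_\Y .
\]
Let $\A(t)$ be the operator of Lemma \ref{lem:lin} for $\Gamma^a(t)$, and let $\mathcal P=\partial_t-\A(t)$. We do not know whether the profiles are linearly stable, so we look only for a right inverse of $\mathcal P$.

\begin{lemma}\label{lem:inverse}
There is $\gamma\in(0,\ep_0/4)$ such that, for all small $t_*$, the operator $\mathcal P:\X\to\Y$ has a right inverse bounded independently of $t_*$.
\end{lemma}

\begin{proof}
For each corner, let $\mathcal P_\infty=\partial_t-\A_\infty(t)$ be the corresponding operator for the exact solution \eqref{ss}. It acts between the analogous spaces on $(0,\infty)\times\R$.

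\textbf{Step 1.} For large $M$, the operators $\mathcal P+M/\T$ and $\mathcal P_\infty+M/\T$ are invertible. Cover space-time by boxes of length $c\varrho$ and duration $c\T$, cut at $t=0$. On each box $\varrho$ and $\T$ are comparable to constants. After magnifying a box to unit size, Lemma \ref{lem:lin} shows that the operator is
\[
\partial_t+a_1|D|+a_2\partial+Ma_3,
\]
up to a remainder controlled by $\|\eta\|_{1+\alpha,\delta}$. The coefficients $a_1$ and $a_3$ are bounded below, since $V\approx\varrho/\T$. For small $c$, the coefficients are close in $C^{1+\alpha}$, relative to their sizes, to functions of time alone.

When the coefficients depend only on time, the propagator is a translated Poisson kernel multiplied by $\exp(-M\int a_3)$. So Duhamel's formula gains a factor comparable to $(2^k+Ma_3)^{-1}$ at frequency $2^k$. With zero initial data, we obtain
\[
\|\eta\|_{L^\infty_tC^{2+\alpha}}+\|Ma_3\eta\|_{L^\infty_tC^{1+\alpha}}\le C\|f\|_{L^\infty_tC^{1+\alpha}} .
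\]
We patch these local inverses with a partition of unity. They are causal and $t^{\gamma+\delta}$ increases, so they respect the time weight. The errors from freezing the coefficients are small with $c$. Those from the cutoffs and the remainder are then $O(1/M)$. A Neumann series gives a causal right inverse, and the same local estimate gives injectivity. The constants are uniform in $t_*$ and $\gamma$, and the argument also applies with $2\delta$ in place of $\delta$.

\textbf{Step 2.} We localize the added term. Put $\mathcal B=M\T^{-1}\sum_i\chi(y/(RL_i))$, each summand being defined near $P_i$. Outside the sets $|y|\le RL_i(t)$, the weights are comparable at all earlier times, and $t/\T\le C(R^{-1/2}+t_*)$. Writing $\eta=\int_0^t\partial_t\eta$, we find
\[
\|(M/\T-\mathcal B)\eta\|_\Y\le CM(R^{-1/2}+t_*)\|\eta\|_\X .
\]
So $\mathcal P+\mathcal B$ and $\mathcal P_\infty+\mathcal B$ have causal inverses, for a large fixed $R$ and small $t_*$. Let
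\[
\mathcal K=\mathcal B(\mathcal P+\mathcal B)^{-1},\qquad\mathcal K_\infty=\mathcal B(\mathcal P_\infty+\mathcal B)^{-1},
\]
where $\mathcal K_\infty$ acts separately at each corner. Both take values in the subspace $\Y_c$ of functions supported in the sets $|y|\le2RL_i$. If $f_c\in\Y_c$ solves $(I-\mathcal K)f_c=\mathcal Kf$, then $\eta=(\mathcal P+\mathcal B)^{-1}(f+f_c)$ solves $\mathcal P\eta=f$. So it suffices to find a right inverse of $I-\mathcal K$ on $\Y_c$.

\textbf{Step 3.} We show that $\|\mathcal K-\mathcal K_\infty\|_{\Y_c\to\Y_c}\to0$ as $t_*\to0$. Let $f\in\Y_c$ have norm one and be supported near one corner, and let $\eta=(\mathcal P_\infty+\mathcal B)^{-1}f$. Since $\T\approx t$ on the support of $f$, its norm does not depend on $\delta$, up to constants. So $\eta$ is also bounded in the space with exponent $2\delta$. In our norms this gains a factor $(t/\T)^\delta\approx t^{\delta/2}$ where $r\approx\sqrt L$.

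By the proof of Lemma \ref{lem:lin}, the same gain holds for the linearized stream function and pressure which define $\A_\infty\eta$, normalized to vanish at the origin. We cut them off at $r\approx\sqrt L$ and transport them to $\Gamma^a$, as in Lemma \ref{lem:approx}. They then solve the equation defining $\A(\chi_1\eta)$, up to an error which is smaller by a positive power of $t$. Lemma \ref{lem:elliptic} gives $\|\A(\chi_1\eta)-\chi_1\A_\infty\eta\|_\Y=o(1)$. Also $\|\eta\,\partial_t\chi_1\|_\Y=o(1)$, because $|\partial_t\chi_1|\le C/t$ and $\eta=\int_0^t\partial_t\eta$. Hence $(\mathcal P+\mathcal B)(\chi_1\eta)=f+o(1)$, uniformly in $f$, which proves the claim.

\textbf{Step 4.} We invert $I-\mathcal K_\infty$. Use the variables $\varsigma=\log t$ and $y/L$, and replace $f$ by $tf/L$. On the whole time axis, $\Y_c$ becomes $e^{\gamma\varsigma}L^\infty(\R;\mathsf E)$. Here $\mathsf E$ consists of tuples of $C^{1+\alpha}$ functions supported in $[-2R,2R]$, one for each corner. By self-similarity, $\mathcal K_\infty$ commutes with translations in $\varsigma$, and it is bounded for every $\gamma\in(0,1)$. Therefore
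\[
\mathcal K_\infty(e^{\nu\varsigma}f_0)=e^{\nu\varsigma}\widehat{\mathcal K}(\nu)f_0,\qquad f_0\in\mathsf E,
\]
with $\widehat{\mathcal K}$ holomorphic in $0<\re\nu<1$. The norm of $\X$ controls one more derivative in space and one in time. So $\widehat{\mathcal K}(\nu)$ is compact, and $\|\widehat{\mathcal K}(\nu)\|\le C/|\nu|$.

By the analytic Fredholm theorem, $I-\widehat{\mathcal K}(\nu)$ is invertible except at finitely many points of each closed substrip. Choose $\gamma\in(0,\ep_0/4)$ so that none of them lies on $\re\nu=\gamma$. Shifting the contour shows that
\[
S(\varsigma)=\frac1{2\pi i}\int_{\re\nu=\gamma}e^{\nu\varsigma}\,\widehat{\mathcal K}(\nu)^2\big(I-\widehat{\mathcal K}(\nu)\big)^{-1}d\nu
\]
satisfies $\|S(\varsigma)\|\le Ce^{\gamma\varsigma-c|\varsigma|}$. So $f\mapsto f+\mathcal K_\infty f+S*f$ is bounded. By Fourier inversion, it is a right inverse of $I-\mathcal K_\infty$ on $C_c^\infty(\R;\mathsf E)$. The identity extends to all $f$, because $\mathcal K_\infty$ is continuous under bounded convergence in the sense of distributions, by local compactness and the injectivity of $\mathcal P_\infty+\mathcal B$.

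Since $\mathcal K_\infty$ is causal, extending by zero and restricting gives a right inverse on $(0,t_*]$, with a bound independent of $t_*$. By Step 3, $I-\mathcal K$ has one too when $t_*$ is small.
\end{proof}

\subsection{Construction of the solution}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The curves $\Gamma^a(t)+\eta\e$ solve \eqref{M} exactly when $\mathcal P\eta=\mathcal R+\mathcal N(\eta)$. By Lemma \ref{lem:approx}, \eqref{Nbound} and $\T\ge ct$, we have on the unit ball of $\X$
\[
\|\mathcal R\|_\Y\le Ct_*^{\ep_0/2},\qquad\|\mathcal N(\eta)-\mathcal N(\tilde\eta)\|_\Y\le Ct_*^\gamma\|\eta-\tilde\eta\|_\X .
\]
Composing with the right inverse of Lemma \ref{lem:inverse} gives a contraction of this ball for small $t_*$. Its fixed point satisfies $|\eta/\varrho|_{2+\alpha}\le Ct^\gamma$. So the curves are embedded, and the definition of $g^a$ gives \eqref{mainest} and the convergence to $\Gamma_0$. By Lemma \ref{lem:lin}, their velocity is $\V^a(1+O(t^\gamma))>0$.

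For higher regularity, fix an interval $[t_0,t_*]$ with $t_0>0$. On it the reference curves are uniformly smooth. A difference quotient of $\eta$ along the curve is bounded in $C^{1+\alpha}$. It solves a small perturbation of the linearized equation, with a right side bounded in $C^{1+\alpha}$. The local estimate of Step 1, with a cutoff in time, bounds it in $C^{2+\alpha}$ at later times. Iterating shows that $\eta$ is smooth in space, and the equation then gives smoothness in time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Condition (S) is clear. In the strip $0<y<1/2$ we have $0<\psi_0<1/2$, with boundary values $0$ and $1/2$. Near each corner the interface is an exact wedge, and $b_i$ is obtained by projecting $\psi_0-\psi_0(P_i)$ onto the first angular eigenfunction. Hence $b_i>0$.

In the strip the interface is a segment with constant tangent $\tau$. So $\tau\cdot\nabla\psi_0$ solves the same elliptic equation there. It is positive on the edges of the strip by Hopf's lemma, and it is positive at infinity. It is also positive near the corners. Indeed, at the lower corner \eqref{wedge} shows that $\tau\cdot\nabla\psi_\omega$ is a positive multiple of
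\[
r^{\lambda-1}\sin\big(\omega+(\lambda-1)\theta\big)\quad\text{in }\Omega_2^+,\qquad r^{\lambda-1}\sin\big(\pi-\omega+(\lambda-1)(\pi-\theta)\big)\quad\text{in }\Omega_1^+,
\]
and both are positive by \eqref{lambda}. The upper corner is treated in the same way. The maximum principle gives $\tau\cdot\nabla\psi_0>0$ throughout the strip, and (RT) follows.
\end{proof}

\end{document}
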